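\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\title{Sharpness of the purely real Welschinger bound\\ for the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Welschinger's lower bound for the number of real rational pseudo-holomorphic plane curves of degree $d$ through $3d-1$ real points is attained for every $d$. We construct a real tame almost complex structure and a configuration of real points such that none of the interpolating real rational curves has a solitary node. The same holds for the plane blown up at a real point.

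\medskip\noindent{\bf MSC2020}: Primary 53D45. Secondary 14N10, 14P99, 32Q65.

\medskip\noindent{\bf Keywords}: real rational curves, enumerative geometry, Welschinger invariants, pseudo-holomorphic curves, floor decomposition.
\end{abstract}

\begin{flushright}\small
{\it Les bornes inf\'erieures fournies par ces invariants\\ sont-elles optimales en g\'en\'eral\,?}\\[2pt]
{\sc J.-Y.~Welschinger} \cite[\S1.2]{W3}
\end{flushright}

\section{Introduction}

Let $J$ be a generic real almost complex structure on $\PP^2$ tamed by the Fubini--Study form, and let $P$ be a set of $3d-1$ real points. By Welschinger's theorem \cite{W1}, the number $R_d(J,P)$ of real rational $J$-holomorphic curves of degree $d$ through $P$ satisfies
\begin{equation}\label{bound}
R_d(J,P)\ge W_d ,
\end{equation}
where $W_d$ is the purely real Welschinger invariant. The right-hand side has been studied at length. Using Mikhalkin's correspondence theorem \cite{Mi}, Itenberg, Kharlamov and Shustin showed that it is positive and logarithmically equivalent to the complex count \cite{IKS1,IKS2}. They later obtained such results for Del Pezzo surfaces by means of recursive formulas, see \cite{IKS3}.

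Much less is known about the least value of the left-hand side. The bound \eqref{bound} is attained, by algebraic curves, for $d\le4$. The case $d=3$ is due to Kharlamov \cite{DK} and the case $d=4$ to Rey. For $d\ge5$ the algebraic question is listed as open in \cite[Probl\`eme 6]{Br} and \cite{BIMS}. Welschinger \cite{W2} proved by neck stretching that the analogous bounds are attained in all degrees when at most one of the points is real. In \cite[\S1.2]{W3} he asked whether his bounds for pseudo-holomorphic curves are sharp in general, and singled out the projective plane.

We answer this question for purely real configurations in the plane:
$$\min_{J,P}R_d(J,P)=W_d\qquad\text{for every } d\ge1$$
(Theorem \ref{tplane}, section \ref{splane}). In fact, for the structures that we construct, no interpolating real curve has any solitary node. A single structure and a single set of $n$ points serve for all degrees with $3d-1\le n$ and all subsets of $3d-1$ points. We prove a similar statement for the plane blown up at a real point (Theorem \ref{tblow}, section \ref{sblow}). Thus $W_d$ counts real curves without signs, and an improvement of \eqref{bound} for algebraic curves, if there is one, must use the integrability of the complex structure. Our structures are not integrable, so the algebraic question remains open. We do not treat configurations containing imaginary points.

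The proof uses a decomposition into floors, modelled on that of Brugall\'e and Mikhalkin \cite{BM}. In the usual decomposition, as in the real Caporaso--Harris formulas \cite{ABL,IKS3}, tangencies of even order produce pairs of real curves of opposite signs. We avoid them by degenerating the ruled surface in a different way. The imaginary part $h$ of the fibre coordinate satisfies a conductivity equation on a curve, and we make the conductivity very large along two circles parallel to the real circle of the base. Then $h$ is almost constant on each loop of the curve over these circles. The one-sidedness of the exceptional curve forces the constant to vanish on loops of odd degree. On loops of even degree it need not vanish, and we add a strong drift which lets such a loop act on only half of its turns. An Euler characteristic count then bounds the number of interpolated points by $3d-1$. In the case of equality, each piece of the curve is governed by a single source of $h$, and the maximum principle excludes solitary nodes.

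\section{Welschinger invariants}\label{sW}

Let $(X,\omega)$ be the plane or its blow-up at a real point, with a real K\"ahler form. An almost complex structure is \emph{real} if the complex conjugation is anti-holomorphic for it. Fix a class $\beta\in H_2(X;\Z)$ and a set $P\subset\R X$ of $c_1(X)\beta-1$ points. We use the following facts from \cite{W1} and \cite[\S\S1.1--1.2]{W3}.

For a generic real $\omega$-tame structure $J$, the rational $J$-holomorphic curves of class $\beta$ through $P$ are irreducible, immersed and nodal. Their number is the Gromov--Witten invariant $N_\beta$. A node of a real curve is \emph{solitary} if its two branches are complex conjugate. Equivalently, it is a point of $\R X$ which is the image of a non-real point of the normalization. If $s(C)$ is the number of solitary nodes of $C$, the sum
$$W_\beta=\sum_{C\ \mathrm{real}}(-1)^{s(C)}$$
depends neither on $J$ nor on $P$. For plane curves of degree $d$ we write $N_d$ and $W_d$.

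We also use that a simple rational curve of class $\beta$ through $P$ is a regular solution of this problem if and only if it is immersed, and likewise for real curves and the real problem (\cite{HLS}, \cite[\S1.3]{W1}).

\section{Curves without solitary nodes}

\subsection{Preliminaries}

Let $X$ be the plane blown up at the origin of a real affine chart. Denote by $E$ the exceptional curve and by $F$ the class of a fibre of the ruling $X\to\PP^1$. A curve of class $aE+bF$ has degree $b$ in the plane and degree $a$ over the base, and $c_1(X)(aE+bF)=a+2b$.

Write the affine coordinates as
$$\Bigl(r\cos\frac{\pi x}{L},\ r\sin\frac{\pi x}{L}\Bigr),\qquad r=\tan\frac y2,\qquad x=t+iu,\quad y=\theta+ih ,$$
where $L>0$ is specified below. This identifies the complement of two imaginary fibres in $X$ with the quotient of $\C\times(\C/2\pi\Z\cup\{\pm i\infty\})$ by
\begin{equation}\label{flip}
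(x,y)\longmapsto(x+L,-y).
\end{equation}
The real structure is $(x,y)\mapsto(\bar x,\bar y)$, and $\R X=\{u=h=0\}$.

Fix $n\ge2$ and numbers $0<\theta_1<\dots<\theta_n<\pi$. Let $\delta_0$ be the least distance between the $2n$ points $\pm\theta_j$ of $\R/2\pi\Z$. For large $T$ put
$$L=2T^{n+1},\qquad I=[L/2,\,L/2+1],\qquad K=T^{n+2},\qquad \nu=e^{-K^2},\qquad \eta=e^{-1/\nu^3},$$
and let $P_j\in\R X$ be the point $(x,y)=(T^j,\theta_j)$, $1\le j\le n$. Choose three smooth functions as follows.
\begin{itemize}
\item The function $\sigma(u,h)\ge1$ is even in each variable. It equals $1$ unless $1<|u|<2$ and $|h|<2$. It equals $\eta^{-2}$ for $1+\eta\le|u|\le1+2\eta$, $|h|\le1$.
\item The function $\varphi(h)$ is even, with $0\le\varphi(h)\le|h|$ and $|\varphi'|\le2$. It equals $|h|$ for $\nu\le|h|\le1$ and vanishes for $|h|\ge2$.
\item The function $\chi$ is a product $\chi_0(t)\chi_1(u)$. Here $\chi_1$ is even, equals $1$ for $|u|\le2$, and vanishes for $|u|\ge3$, while $\chi_0(t+L)=-\chi_0(t)$. On $[0,L]$ the derivative $\kappa=\chi_0'$ lies between $0$ and $K$, equals $K$ on $I$, and vanishes outside the $1/K$-neighbourhood of $I$.
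\end{itemize}
Define $J_T$ by declaring the forms
$$dx\qquad\text{and}\qquad d\theta-\varphi(h)\,d\chi+i\sigma\,dh$$
to be of type $(1,0)$. This structure is invariant under \eqref{flip}, and it is standard for $|h|\ge2$ and for $|u|\ge3$. So it is a smooth real almost complex structure on $X$, and the ruling is holomorphic for it. The equations $h=\mathrm{const}$, $\theta-\varphi(h)\chi=\mathrm{const}$ define $J_T$-holomorphic spheres, which we call \emph{leaves}. One of them is $E$.

A real structure is \emph{admissible} if it is obtained from $J_T$ by changing the complex structure of the fibres over $4<|u|<5$, keeping their orientation and keeping the ruling and the leaves holomorphic.

\begin{theorem}\label{tmain}
For all sufficiently large $T$ the following holds. Let $J$ be admissible, and let $f:\PP^1\to X$ be a real $J$-holomorphic map of class $aE+bF$, where $1\le a\le b$ and $b\ge2$. Suppose that $f(\R\PP^1)$ contains $N=a+2b-1$ of the points $P_j$. Then $f^{-1}(\R X)=\R\PP^1$.
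\end{theorem}

The proof is completed in section \ref{sproof}. We argue by contradiction. Suppose that there is a sequence of such maps with $T\to\infty$, each with a non-real point $z$ at which $u=h=0$. All limits below refer to this sequence. We pass to subsequences freely, so that $a$, $b$ and all combinatorial data are constant. Constants do not depend on $T$, and $O(T^{-\infty})$ means smaller than every power of $T$.

Let $D$ be the closed half of $\PP^1$ containing $z$. Choose on $\partial D$ one preimage of each of the $N$ points, and call these the \emph{marks}. We regard $x,\theta,h$ as functions on $\PP^1$, defined up to \eqref{flip}. Over $|u|\le2$ they satisfy
\begin{equation}\label{pde}
\theta_t=\sigma h_u+\kappa\varphi(h),\qquad \theta_u=-\sigma h_t,\qquad
\operatorname{div}(\sigma\nabla h)+\kappa\,\partial_u\varphi(h)=0 .
\end{equation}
A \emph{pole} is a point where $h=\pm\infty$. Away from the poles, $h$ obeys the maximum principle. It is harmonic where $|u|<1$ and $\kappa=0$. Let $h^*=\max(-1,\min(h,1))$.

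\begin{lemma}\label{lenergy}
There are at most $b$ poles in $D$. For $0\le\lambda_1<\lambda_2\le1$,
\begin{equation}\label{energy}
\int_{\{|u|\le2,\ \lambda_1<|h|<\lambda_2\}}\sigma|\nabla h|^2\,dt\,du\le4\pi b\,(\lambda_2-\lambda_1).
\end{equation}
\end{lemma}

\begin{proof}
The function $\cos y=(1-r^2)/(1+r^2)$ defines a pencil of conics, and $J$ is standard near its base points. So it induces a map $\PP^1\to\PP^1$ of degree at most $2b$. The poles are the preimages of $\infty$. They count positively and come in conjugate pairs, which gives the first claim.

The form $(d\theta-\varphi(h)d\chi)\wedge dh$ is non-negative on the curve and equals $\sigma|\nabla h|^2dt\wedge du$ over $|u|\le2$. Integrate it over $\{\lambda_1<|h|<\lambda_2\}$. The term $d\theta\wedge dh$ gives at most $2b\cdot2\pi(\lambda_2-\lambda_1)$. The other term gives zero by Stokes' formula, since $\Psi(h)\,d\chi$ is a globally defined form for every odd function $\Psi$.
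\end{proof}

\subsection{Loops and their potentials}

By \eqref{energy} and the Cauchy--Schwarz inequality, there is $u_0\in[1+\eta,1+2\eta]$ such that the total variation of $h^*$ over the two circles $|u|=u_0$ is $O(\sqrt{L\eta})$, and hence less than $\nu$. We may assume that no pole and no critical point of $x$ lies over these circles. Let $D_0$ be the component of $D\cap\{|u|\le u_0\}$ containing $\partial D$. The point $z$ lies in $D_0$ or in one of the discs that make up $D\setminus D_0$.

The boundary components of $D_0$ other than $\partial D$ are called \emph{loops}. A loop is \emph{upper} or \emph{lower} according to the sign of $u$. It covers a circle of the base with some degree $g$. Since the conjugation exchanges the two halves of $\PP^1$, the total degree of $D\cap\{|u|=u_0\}$ is $a$. In particular,
\begin{equation}\label{degsum}
\sum_{\text{loops}}g\le a ,
\end{equation}
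and equality implies $D_0=D\cap\{|u|\le u_0\}$.

The \emph{potential} of a loop is the minimum $p$ of $|h^*|$ on it. On an arc of the loop lying over an interval of the $t$-axis, $h^*$ stays within $\nu$ of one of the numbers $\pm p$, the \emph{value} of the arc. By \eqref{flip}, the values alternate in sign on successive turns. Therefore \emph{a loop with $p>0$ has even degree}.

\begin{lemma}\label{lcollar}
Let $w\in D_0$ and $|u(w)|\ge1$. Let $U$ be the component through $w$ of $D_0\cap\{|x-x(w)|\le\nu\}$. If $U$ contains no pole, then $h^*(w)$ is within $2\nu$ of the interval spanned by the values of the arcs of loops in $U$.
\end{lemma}

\begin{proof}
We use the Courant--Lebesgue argument. By \eqref{energy}, there is a radius $r\in(2\eta,\nu)$ such that the variation of $h^*$ over $|x-x(w)|=r$ is $O(\log(\nu/2\eta)^{-1/2})<\nu$. Every arc of $U$ over this circle ends on a loop. Now apply the maximum principle.
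\end{proof}

Thus we may compare $h$ with barriers on $\{|u|\le1\}$, where $\sigma=1$, taking the values of the loops as boundary data up to an error $2\nu$. We do this below without further mention. Where $\kappa=0$, we use the positive superharmonic barrier
\begin{equation}\label{barrier}
e^{-|t-t_0|}\cos u .
\end{equation}

We may assume that $\log p/\log T$ and $Kp$ have finite or infinite limits for every loop. Choose $\alpha_j\in(j,j+1)$, $0\le j\le n$, such that each product $pT^{\alpha_j}$ tends to $0$ or to $\infty$. Call a loop
$$\text{\emph{cold} if }Kp\to0,\qquad\text{\emph{warm} if }0<\lim Kp<\infty,\qquad\text{\emph{hot} if }Kp\to\infty .$$
The \emph{rank} of a hot loop is the least $j\le n$ with $pT^{\alpha_j}\to\infty$, and is $n+1$ if there is no such $j$.

An interval of the $t$-axis is \emph{clean} if $D_0$ has no pole and no critical point of $x$ over it. Over a clean interval, $D_0$ is a disjoint union of strips. The components of $D_0\cap\{t=\mathrm{const}\}$ in these strips are called \emph{sections}. A \emph{full} section joins an upper loop to a lower one. A \emph{half-section} joins a loop to a point of $\partial D$, its \emph{foot}.

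The number of poles and critical points is bounded. So we can choose
$$s_j\in[T^{\alpha_j},2T^{\alpha_j}]\ \ (0\le j\le n),\quad s_{n+1}\in[\tfrac18L,\tfrac14L],\quad s_*\in I,\quad s_{n+2}\in[\tfrac58L,\tfrac34L],$$
each the midpoint of a clean interval which occupies a fixed fraction of the indicated range and does not contain $t(z)$. Put $s_{n+3}=s_0+L$. From now on $t$ ranges over $[s_0,s_{n+3}]$.

\begin{lemma}\label{lsections}
(1) Suppose that a section over $s_j$, $i\le j\le n+2$, has an end on a loop of rank $i\le n$, or that a section over $s_*$ has an end on a loop of rank $n+1$. Then the section is full, its two ends lie on loops of the same rank, and their values have the same sign.

(2) Suppose that the values at the ends of a section over $s_j$ tend to $0$, the value at a foot being $0$. Then, within distance $1$ of the section, $h$ differs by $O(T^{-\infty})$ from the linear function of $u$ with these end values.
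\end{lemma}

\begin{proof}
(1) Fix $i\le n+1$. Choose $\lambda\to0$ negligible compared with all potentials of rank $\le i$, such that $\lambda T^{\alpha_i}\to\infty$ if $i\le n$, and $\lambda K\to\infty$ if $i=n+1$. All other potentials are then $o(\lambda)$. Consider a strip with one side on a loop of rank $\le i$, say with positive value. We show that $h<\lambda$ on the other side is impossible. Applying this for each $i$ and to both sides gives the claim.

Over $s_j$, every section of the strip would cross the band $\lambda<h<2\lambda$. The integral \eqref{energy} over this band would be at least a constant times $\lambda^2s_j$. This contradicts \eqref{energy}, because $\lambda s_j\to\infty$.

Over $s_*$, take a function $G$ rising from $0$ to $1$ on $[\lambda,2\lambda]$, with $G'=O(\lambda^{-1})$ and $G''=O(\lambda^{-2})$. Take a bump function $\psi(t)$ of integral $1$ on the clean interval. Multiply \eqref{pde} by $\psi G'(h)$ and integrate over the part $|u|\le1$ of the strip. Since $\varphi(h)=h$ on the band, we get
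$$K=\Bigl|K\int\psi\,\partial_uG(h)\Bigr|=\Bigl|\int\psi\,G''(h)|\nabla h|^2+\int\psi'G'(h)h_t\Bigr|=O(\lambda^{-1})$$
by \eqref{energy}. This contradicts $\lambda K\to\infty$.

(2) By \eqref{energy}, the first and the last quarter of the strip contain sections on which the variation of $h^*$ tends to $0$. So $|h|<1$ on them. Between them, compare the difference of $h$ and the linear function with barriers \eqref{barrier}. The strip has length at least a constant times $T^{\alpha_0}$, and the claim follows.
\end{proof}

\subsection{Floors}

The intervals $Z_j=[s_{j-1},s_j]$, $1\le j\le n+3$, are the \emph{zones}. The point $P_j$ lies over $Z_j$, and $\kappa$ vanishes outside $Z_{n+2}$. A \emph{floor} is a component of the part of $D_0$ over a zone. Its boundary consists of sections, arcs of $\partial D$, and arcs of loops. Each of the latter spans the zone, and we call them the \emph{rims} of the floor.

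A rim over $Z_j$ is \emph{strong} in two cases:
\begin{itemize}
\item its loop is hot, of rank at most $j$;
\item $j=n+2$, its loop is warm, and $uh>0$ on it.
\end{itemize}
A warm loop of degree $g$ has exactly $g/2$ strong rims. The value of a rim over $Z_j$ which is not strong is $o(1/|Z_j|)$. A \emph{source} of a floor is a pole in it or a strong rim of it.

\begin{lemma}\label{llocal}
(1) Let $x_0$ be real and $r\le1/4$. Let $U\subset\PP^1$ be a component of $\{|x-x_0|<2r\}$ without poles. The variation of $\theta$ along $\partial D\cap U\cap\{|x-x_0|\le r\}$ is at most $C(1+r\sup_U\kappa)\sup_U|h|$.

(2) Let $Y$ be a component of the part of $D_0$ over $[t_0-\delta,t_0+\delta]\subset I$, with $|h|\le1$ on $Y$. Suppose that the arcs of upper loops in $Y$ have values at most $\mu$, where $\mu\ge0$. Then
$$h\le\mu+2\nu+3e^{-\delta^2K/64}\qquad\text{on }\ Y\cap\{|t-t_0|\le\delta/2,\ |u|\le1/2\}.$$
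The same bound holds for $-h$ if the arcs of lower loops have values at least $-\mu$.
\end{lemma}

\begin{proof}
(1) By \eqref{pde}, $\Delta|h|+\kappa\,\partial_u(\operatorname{sign}(h)\varphi(h))$ is the positive measure $2|\nabla h|\,ds$ on $\{h=0\}$. On $\partial D$ we have $|d\theta|=|\nabla h|\,ds$. Test the measure against a cutoff function of $x$.

(2) Put $\gamma=\delta K/16$, $\beta=\delta^2K/128$, and
$$B=\mu+2\nu+e^{-K(u+1)}+2e^{\beta(1-u)-\gamma\delta}\cosh\gamma(t-t_0).$$
Since $\gamma^2+\beta^2\le K\beta$, we have $\Delta B+KB_u\le0$. Also $h\le B$ on the boundary of $Y\cap\{|u|\le1\}$. Where $h>B$, equation \eqref{pde} reads $\Delta h+Kh_u=0$. Hence $h\le B$, which gives the bound. The last assertion follows by conjugation.
\end{proof}

\begin{lemma}\label{lquiet}
If a floor $V$ has no source, the variation of $\theta$ along $\partial D\cap V$ tends to $0$.
\end{lemma}

\begin{proof}
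Let $V$ lie over $Z_j$. By Lemma \ref{lsections}(2) and the maximum principle, $h=o(1/|Z_j|)$ on $V$ and within distance $1$ of its boundary sections. If $j\ne n+2$, it suffices to sum the estimates of Lemma \ref{llocal}(1).

If $j=n+2$, then $h=O(1/K)$ on $V$. By Lemma \ref{llocal}(1), the variation is $O(L/K)=o(1)$ away from $I$, and it is $O(\delta)+o(1)$ within distance $\delta$ of the ends of $I$. The upper rims have values at most $o(1/K)$ and the lower ones at least $-o(1/K)$. So Lemma \ref{llocal}(2) gives $h=o(1/K)$ for $|u|\le1/2$ over the rest of $I$, and the variation there is $o(1)$. Finally, $\delta$ is arbitrary.
\end{proof}

\subsection{Counting the marks}

Form a graph in $D$ as follows. Its vertices are the discs bounded by the hot loops. Its edges are the sections over $s_{n+1}$ which end on loops of rank $\le n$, and the sections over $s_*$ which end on loops of rank $n+1$. A component of this graph is a \emph{cluster}.

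By Lemma \ref{lsections}(1), all loops of a cluster have the same rank, and the valency of a vertex equals the degree of its loop. Let $g$ be the sum of the degrees in a cluster. The cluster has $g/2$ edges. It contains an upper and a lower loop, both of even degree, so $g\ge4$. All valencies are even, so no edge disconnects the cluster. Hence at most $g/2$ sides of edges face the component of the complement of the cluster which contains $\partial D$. We call these its \emph{exterior sides}.

\begin{lemma}\label{lconf}
Consider a cluster of rank $i\le n$. The points $s_i,\dots,s_{n+2}$ divide $\R/L\Z$ into arcs. Over all these arcs but one, every floor with a rim on the cluster is separated from $\partial D$ by hot loops and full sections.
\end{lemma}

\begin{proof}
Take the discs bounded by all loops of rank $i$, together with all sections over $s_i,\dots,s_{n+2}$ which end on them. These sections are full by Lemma \ref{lsections}(1). Let $H$ be the component of this set containing the cluster. The component of $D\setminus H$ adjacent to $\partial D$ is an annulus. Its inner boundary is a closed walk along loops and sections. Whenever the walk reaches one of $s_i,\dots,s_{n+2}$ along a loop, it meets a section and turns back. So it lies over a single arc.
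\end{proof}

Call a mark \emph{busy} if its floor has a source. Let $v$ be the number of poles in $D_0$, let $q$ be the number of clusters, and let $m$ be the number of marks which are not busy. A zone carries at most one mark, so a pole makes at most one mark busy. Each arc in Lemma \ref{lconf} contains at most one zone $Z_j$ with $i\le j\le n$, so the same is true of a cluster. Thus
\begin{equation}\label{busy}
N-m\le v+q .
\end{equation}
As $v\le b$, $q\le a/4$ and $b\ge2$, it follows that $m\ge2$.

From each mark that is not busy, follow $\partial D$ to an end of its zone, and \emph{select} the half-section with that foot. By Lemma \ref{lquiet}, $\theta$ at this foot tends to the corresponding number $\theta_j$. So the $m$ selected feet are distinct, and
\begin{equation}\label{gap}
\text{between consecutive selected feet, $\theta$ varies by at least $\delta_0-o(1)$.}
\end{equation}

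An \emph{island} is a disc bounded by a cold or warm loop, or a cluster together with everything that it encloses. Remove from $D$ the islands and the selected half-sections. The components of what remains are the \emph{regions}. An \emph{anchor} is a pole of $D_0$, a strong rim of a warm loop, or an exterior side of a cluster. An anchor belongs to at most one region.

\begin{proposition}\label{pcount}
(1) Cold loops have degree $1$ and potential $0$. Warm loops have degree $2$. A cluster consists of two loops of degree $2$ joined by two edges. Moreover, $z\in D_0$.

(2) Every island is joined to $\partial D$ by a selected half-section. Every region is a disc and has exactly one anchor.

(3) Every pole of $D_0$ lies in a floor containing a mark. Every cluster has rank between $1$ and $n$. In particular, all potentials tend to $0$.

(4) If one rim of a floor over $Z_{n+2}$ lies on a hot loop, then all its rims do.
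\end{proposition}

\begin{proof}
Let $k$ be the number of islands. The first half-section joining an island to $\partial D$ does not create a new region, and each further one does. So there are at least $m+1-k$ regions. Equality holds only if every island is joined to $\partial D$, and then all regions are discs.

Every region $R$ has an anchor. Indeed, $R$ contains an arc of $\partial D$ between consecutive selected feet. By \eqref{gap} and Lemma \ref{lquiet}, this arc passes through a floor $V$ with a source. If an edge over $s_*$ cuts $V$, then $R$ has an exterior side. Otherwise $V$ lies in $R$. If the source is a pole or a warm rim, it is an anchor. If it is a hot rim, follow its loop, inside $[s_0,s_{n+3}]$, to $s_{n+1}$, or to $s_*$ if the rank is $n+1$. By Lemma \ref{lsections}(1) we meet no half-section on the way. So we arrive at an exterior side belonging to $R$.

Counting anchors, we obtain
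$$m+1-k\le v+\sum_{\text{warm}}\frac g2+\sum_{\text{clusters}}\frac g2 .$$
Add \eqref{busy}, and use Lemma \ref{lenergy} and \eqref{degsum}:
$$a+2b=N+1\le2v+\sum_{\text{cold}}1+\sum_{\text{warm}}\Bigl(1+\frac g2\Bigr)+\sum_{\text{clusters}}\Bigl(2+\frac g2\Bigr)\le2b+\sum_{\text{loops}}g\le 2b+a .$$
All the inequalities used are therefore equalities. This gives (1) and (2).

Equality in \eqref{busy} shows that each pole and each cluster makes a mark busy. So a cluster has rank $i\le n$, and it has a rim on a floor which meets $\partial D$ and lies over some $Z_j$ with $j\le n$. One of its two exterior sides faces towards increasing $t$. This side is the only anchor of its region. By the argument above, the cluster therefore also has a rim on a floor which meets $\partial D$ and lies over $Z_{n+2}$ or $Z_{n+3}$. Both floors lie over the exceptional arc of Lemma \ref{lconf}. Hence this arc is $[s_{n+2},s_i+L]$, and $i\ge1$. This proves (3).

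It follows that a floor over $Z_{n+2}$ with a hot rim is separated from $\partial D$ by hot loops and full sections. A cold or warm loop adjacent to it could not be joined to $\partial D$ by a half-section. This proves (4).
\end{proof}

\subsection{Proof of Theorem \ref{tmain}}\label{sproof}

We need a quantitative form of Hopf's lemma.

\begin{lemma}\label{lhopf}
Let $\Omega$ be the open unit disc or its upper half, with coordinate $\zeta$, and let $M\subset\Omega\cap\{|\zeta|\ge1/4\}$ be compact. There is a constant $C$ with the following property. Let $h\ge-\eps$, $\eps>0$, solve $\Delta h+w\cdot\nabla h=0$ in $\Omega$, where $|w|\le B$, except possibly at one point of $\{|\zeta|<1/8\}$ where $h=+\infty$. In the case of the half-disc, let $h=0$ on the diameter. If $\max_Mh\ge e^{C(1+B)}\eps$, then $h>0$ on $\Omega\cap\{|\zeta|<1/8\}$.
\end{lemma}

\begin{proof}
Put $\mu=\max_Mh$. Apply Harnack's inequality to $h+\eps$ along a chain of discs of radius comparable to $1/(1+B)$. This gives $h\ge e^{-C_1(1+B)}\mu$ on a fixed small disc in $\Omega$. In the complement of that disc, the usual exponential barriers \cite[\S3.2]{GT} give, for $|\zeta|<1/8$,
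$$h\ge\bigl(e^{-C_2(1+B)}\mu-e^{C_2(1+B)}\eps\bigr)\operatorname{dist}(\zeta,\partial\Omega).\qedhere$$
\end{proof}

{\bf Step 1. The source governing $z$.}
By Proposition \ref{pcount}, the disc enclosed by a cluster contains no loop and no pole. By Lemma \ref{lsections}, $h$ does not vanish on its boundary. So $h$ does not vanish inside, and $z$ is not there. Hence $z$ lies in a region $R$, and in a floor $V\subset R$.

Define a set $\Sigma$ as follows. If the anchor of $R$ is a pole or a warm rim, $\Sigma$ is the anchor. If it is an exterior side of a cluster of rank $i$, then $\Sigma$ is this side together with the two adjacent arcs of loops. These arcs are taken over $[s_{i-1},s_{n+1}]$ or over $[s_{n+1},s_{n+3}]$, according to the direction in which the side faces. The set $\Sigma$ is connected, and $h$ has constant sign on it. It contains all sources of all floors in $R$, since each source leads to an anchor as in the proof of Proposition \ref{pcount}. Replacing $D$ and $z$ by their conjugates if necessary, we assume that $h>0$ on $\Sigma$.

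Suppose that $V$ lies over $Z_{n+2}$. Then it has no pole. If it had a hot rim, all its rims would lie in $\Sigma$ by Proposition \ref{pcount}(4), and $h$ would be positive on $V$. Therefore
\begin{equation}\label{small}
\text{if $V$ lies over $Z_{n+2}$, it has no hot rim, and $h=O(1/K)$ on $V$.}
\end{equation}

We may assume that $t(z)-L/2$ has a finite or infinite limit, and that so does $x(w)-x(z)$ for every pole or critical point $w$ over $|u|\le u_0$. Fix a small $\rho>0$, independent of $T$, such that for each finite limit of the latter kind neither its modulus nor the modulus of its real part lies in $(0,3\rho]$. Further smallness conditions on $\rho$ appear below. The constants in $O(\rho)$ do not depend on $\rho$. If $\Sigma$ is a warm rim, we replace it by its part lying over the points of $I$ at distance at least $4\rho$ from the ends of $I$.

\medskip
{\bf Step 2. Parts of $R$ which miss $\Sigma$.}
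Let $\gamma\subset V$ be a full section over $t(z)\pm\rho$, or an arc over the circle $|x-x(z)|=\rho$ with ends on $\partial D$. It cuts the disc $R$ into two parts. Suppose that one of them, $Q$, misses $\Sigma$. Suppose also that $h\to0$ uniformly on $\gamma$ and, if $\gamma$ is an arc, on its component of $\{\rho/2\le|x-x(z)|\le2\rho\}$. We claim that
\begin{equation}\label{inert}
\text{the variation of $\theta$ along $\partial D\cap Q$ is $O(\rho)+o(1)$.}
\end{equation}

The floors in $Q$ other than $V$ have no source, so Lemma \ref{lquiet} applies to them. If $V$ lies over $Z_j$ with $j\ne n+2$, the barrier \eqref{barrier} gives
$$|h|\le o(1/|Z_j|)+o(1)\,e^{-|t-t(z)|}\qquad\text{on }Q\cap V,$$
and we sum the estimates of Lemma \ref{llocal}(1) with $r=\rho/10$. If $j=n+2$, then \eqref{small} and Lemma \ref{llocal}(1) bound by $O(\rho)+o(1)$ the variation within distance $6\rho$ of $t(z)$ and of the ends of $I$. Over the rest of $I$ the set $Q$ contains no part of a strong rim, and we conclude as in Lemma \ref{lquiet}. This proves \eqref{inert}.

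We take $\rho$ so small that the terms $O(\rho)$ here and in the next step are less than $\delta_0/4$.

\medskip
{\bf Step 3. A disc around $z$.}
Let $U\subset\PP^1$ be the component of $\{|x-x(z)|<2\rho\}$ containing $z$. Then $U\cap D\subset V$. We claim that $U$ is a disc.

Suppose first that a boundary circle of $U$ lies in the interior of $D$. It bounds a disc in $R$, on which $|x-x(z)|\le2\rho$ by the maximum principle. This disc is $U$.

Otherwise $U$ is real, and each of its boundary circles meets $D$ in an arc with ends on $\partial D$. Suppose that there are at least two such arcs. The parts of $R$ that they cut off from $U$ are disjoint, so one of these parts misses $\Sigma$. We can push the corresponding arc inwards to lie over $|x-x(z)|=r$, where $r\to0$ slowly, without crossing a pole or a critical point. By the Courant--Lebesgue argument we may choose $r$ such that the variation of $h^*$ on the new arc tends to $0$. Since $h=0$ at its ends, the maximum principle shows that $h\to0$ on the whole part of $V$ beyond it.

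Let $\gamma$ be the position of this arc over the circle of radius $\rho$, and let $Q$ be the part of $R$ beyond $\gamma$. Then \eqref{inert} holds. The variation of $\theta$ along $\gamma$ is also $O(\rho)+o(1)$, by \eqref{pde} and interior gradient estimates. (Over $Z_{n+2}$, apply them on discs of radius $1/K$ and use \eqref{small}.) Let $D'$ be the part of $D$ cut off by $\gamma$ which contains $Q$. We distinguish three cases according to the number of selected feet on $\partial D'$.
\begin{itemize}
\item If there is none, then $D'$ contains no island, by Proposition \ref{pcount}(2). The maximum principle on the union of $D'$ and its conjugate gives $|x-x(z)|\le\rho$ on $D'$. This is false.
\item If there is one, then $D'$ contains a single island, and the whole boundary of this island is adjacent to $Q$. As $Q$ misses $\Sigma$, the island is bounded by a cold loop, which has degree $1$. So $\partial D'$ goes once around the base, and $\theta$ returns along it with the opposite sign. But $\theta$ is close to some $\theta_j$ at the foot and varies by less than $\delta_0/2+o(1)$. This is impossible.
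\item If there are at least two, then the first and the last are joined through $\gamma$ by a path along which $\theta$ varies by less than $\delta_0/2+o(1)$. This is impossible, since they belong to different marks.
\end{itemize}
The claim follows.

There is a non-real point of $U\cap D$ over one of the points $x(z)\pm\rho$. This is clear if $U$ is not real. If $U$ is real, it contains $z$ and $\bar z$, so its degree over the base is at least $2$. Its real part is a single arc. Hence only two of the at least four points of $U$ over $x(z)\pm\rho$ are real.

Let $e$ be the full section through such a non-real point, and let $t_e=t(z)\pm\rho$ be its position. It lies in a strip over a clean interval of length $\rho$ centred at $t_e$. Let $M$ be the square $|t-t_e|\le\rho/4$, $|u|\le\rho/4$ in this strip.

\medskip
{\bf Step 4. Positivity on $M$.}
We first observe that
\begin{equation}\label{alt}
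\text{either $e$ has an end on $\Sigma$, or $\sup\nolimits_e|h|$ does not tend to $0$.}
\end{equation}
Otherwise $e$ cuts off a part $Q$ of $R$ to which \eqref{inert} applies. The rest of the boundary of $Q$ runs from an upper loop to a lower one and contains no exterior side. So it contains an arc of $\partial D$ between two consecutive selected feet. This contradicts \eqref{gap}.

There are now three cases.

(a) \emph{The anchor is a pole.} By \eqref{alt}, we may assume that $\sup_e|h|$ is bounded away from $0$. All potentials tend to $0$, so $h\ge-o(1)$ on $V$. In the strip around $e$, the function $h$ is harmonic for $|u|<1$ and tends to $0$ for $|u|\ge1$. Harnack's inequality up to the horizontal sides shows that $\max_Mh$ is bounded below by a positive constant.

(b) \emph{The anchor is an exterior side.} Then $h\to0$ on $V$. By \eqref{alt}, $e$ ends on a strong hot rim, of value $p>0$. By \eqref{small}, $\kappa=0$ on $V$. The strong rims of $V$ have positive values, and the others have values $o(p)$. Since $p\ge T^{-n-1}$, Lemma \ref{lsections}(2) and the maximum principle give $h\ge-o(p)$ on $V$. The harmonic measure of the strong side of the strip around $e$ then gives $\max_Mh\ge cp$ with a constant $c>0$.

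(c) \emph{The anchor is a warm rim.} Again $h\to0$ on $V$, so $e$ ends on $\Sigma$. Thus $V$ lies over $Z_{n+2}$, and the upper end of $e$ has value $p$ with $\lim Kp>0$. Since $\Sigma$ was shortened, $t(z)$ stays at a positive distance from the ends of $I$. Let $2\delta$ be the limit of this distance. It does not depend on $\rho$, so we may have chosen $\rho$ small compared with $\delta^2$. The lower rims of $V$ are cold, or warm and not strong, so their values are non-negative. By Lemma \ref{llocal}(2),
\begin{equation}\label{err}
h\ge-4e^{-\delta^2K/64}\qquad\text{on }U\cap D .
\end{equation}
Take a bump function $\psi(t)\ge0$ of integral $1$ supported in $|t-t_e|\le\rho/4$. In the strip around $e$, for $|u|\le1$, put
$$H(u)=\int\psi h\,dt,\qquad\Phi(u)=H'(u)+K\int\psi\,\varphi(h)\,dt .$$
By \eqref{pde} and \eqref{small}, $\Phi'=-\int\psi''h\,dt=o(1)$. Since $\varphi(h)\ge h-\nu$, we have $H'+KH\le\Phi(0)+o(1)$. Integrating from $0$ to $1$ and using $H(1)\ge p-2\nu$, we find $\Phi(0)\ge Kp-o(1)$. On the other hand, averaging $\Phi$ over $|u|\le\rho/4$ gives $\Phi(0)\le K\max_M|h|+o(1)$. In view of \eqref{err}, it follows that $\max_Mh\ge p/2$.

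\medskip
{\bf Step 5. Conclusion.}
Identify $U$ conformally with the unit disc, compatibly with the conjugation if $U$ is real. Then $(x-x(z))/2\rho$ is a Blaschke product of fixed degree $l$ whose critical values tend to $0$. Place the origin at a point where this function tends to $0$, choosing a real point if $U$ is real. The Blaschke products then converge to a unimodular multiple of $\zeta^l$. So $z$ tends to the origin, as does the pole if $U\cap D$ contains one. The set $M$ stays in a compact subset, independent of $\rho$, of the part $|\zeta|\ge1/4$ of the open disc or half-disc.

In the coordinate $\zeta$, equation \eqref{pde} has the form required in Lemma \ref{lhopf}. In cases (a) and (b) we have $B=0$, and the negative part of $h$ is $o(\max_Mh)$. In case (c) we have $B=O(\rho K)$, and $\max_Mh$ is of order $1/K$. By \eqref{err}, the hypothesis of the lemma holds for large $T$, since $\rho$ is small compared with $\delta^2$. In all cases $h(z)>0$. This contradicts the choice of $z$ and proves Theorem \ref{tmain}. \qed

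\section{Applications}

\subsection{The plane blown up at a real point}\label{sblow}

\begin{theorem}\label{tblow}
For every $n$ there are a real K\"ahler form $\omega$ on $X$, a set $P\subset\R X$ of $n$ points, and a generic real $\omega$-tame almost complex structure with the following property. Let $\beta=aE+bF$, where $0\le a\le b$ and $b\ge1$, and let $P'\subset P$ consist of $a+2b-1$ points. Then no real rational curve of class $\beta$ through $P'$ has a solitary node. In particular, there are exactly $W_\beta$ such curves.

Moreover, if $a=b$, all rational curves of class $\beta$ through $P'$ are disjoint from $E$.
\end{theorem}

Fix $T$ as in Theorem \ref{tmain}, and put $P=\{P_1,\dots,P_n\}$.

\begin{lemma}\label{ltrans}
For a generic admissible $J$, a simple $J$-holomorphic sphere of class $\beta$ passes through at most $c_1(X)\beta-1$ points of $P$. If equality holds and the sphere is real, then it is immersed and the preimages of these points are real.
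\end{lemma}

\begin{proof}
Fibres and leaves are embedded and contain at most one point of $P$, and $E$ contains none. So the lemma holds for them.

For any other simple sphere, we show that the universal moduli space over the admissible structures is regular and that evaluation at finitely many distinct points is a submersion. Let $a\ge1$ be the degree over the base. The linearized operator preserves the vertical subbundle and induces the surjective operator $\bar\partial$ on the quotient $\mathcal O(2a)$. The projections of the evaluation points can be displaced arbitrarily. At the at most $2a-2$ critical points of the projection we use a holomorphic section of $\mathcal O(2a)$, and at the other points we move the point in the domain.

Since the sphere is not a leaf, variations of the complex structure of the fibres produce arbitrary vertical $(0,1)$-forms supported near a generic point over $4<|u|<5$. The usual unique continuation argument \cite[\S\S3.2, 3.4]{MS} then gives surjectivity in the vertical direction. This argument is compatible with the conjugation, for real and for non-real spheres, as in \cite[\S1]{W1}.

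By the Sard--Smale theorem, all moduli spaces with point constraints in $P$ are regular for generic $J$. The dimension for $l$ points is $c_1(X)\beta-1-l$ for real spheres and twice this number for non-real ones. For a real sphere it drops by $2$ if one of the points has a non-real preimage. Finally, a regular sphere in a zero-dimensional moduli space is immersed (section \ref{sW}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{tblow}]
Take $J$ as in Lemma \ref{ltrans}. The ruling is $J$-holomorphic and $J$ preserves the orientation of the fibres. So, by Thurston's argument, $J$ is tamed by a real K\"ahler form $\omega$, obtained from any such form by adding a large multiple of an area form of the base.

We show that every generic real structure $J'$ close enough to $J$ has the required properties. There are finitely many pairs $(\beta,P')$, so we fix one. Consider rational $J'$-holomorphic curves of class $\beta$ through $P'$, with $J'\to J$, and a Gromov limit of them. Let $\beta_j$ be the classes of the distinct simple spheres underlying this limit, and let $m_j$ be their multiplicities. By Lemma \ref{ltrans}, each $c_1(X)\beta_j$ is positive, and
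$$\sum_jm_j\,c_1(X)\beta_j-1=|P'|\le\sum_j\bigl(c_1(X)\beta_j-1\bigr).$$
Hence the limit is a single simple sphere $f$, and the convergence is smooth. If $a=b$, then $f$ misses $E$ by positivity of intersections, and so do the nearby curves.

Suppose that the curves are real. Then $f$ is a real immersion, and the preimages of the points of $P'$ are real. If $b\ge2$, Theorem \ref{tmain} gives $f^{-1}(\R X)=\R\PP^1$. If $b=1$, the same holds because $f$ is an embedding by the adjunction formula. This property is open among real immersions. Indeed, $f(w)\in\R X$ means $f(w)=f(\bar w)$, and for $w$ near $\R\PP^1$ local injectivity forces $w=\bar w$. Thus the curves have no solitary nodes once $J'$ is close to $J$.
\end{proof}

\subsection{The projective plane}\label{splane}

\begin{theorem}\label{tplane}
For every $n$ there are a set $P\subset\R\PP^2$ of $n$ points and a generic real almost complex structure $J$ on $\PP^2$, tamed by the Fubini--Study form, with the following property. For every $d$ and every subset $P'\subset P$ of $3d-1$ points, no real rational $J$-holomorphic curve of degree $d$ through $P'$ has a solitary node. In particular,
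$$R_d(J,P')=W_d ,$$
and the bound \eqref{bound} is sharp in every degree.
\end{theorem}

\begin{proof}
Take the data of Theorem \ref{tblow}. The Gromov--Witten invariant of the class $d(E+F)$ on $X$ equals $N_d$. So for each $d$ and $P'$ we have $N_d$ immersed rational curves, none of which meets $E$. Regard them as curves in $\PP^2$. There are finitely many in all, so they avoid a ball $B$ centred at the origin.

Near the origin, $\omega$ has a conjugation-invariant potential of the form $c\log\|w\|+O(1)$, where $c>0$ and $w\in\C^2$. Replace this potential by its regularized maximum with $\|w\|^2-A$, where $A$ is large. We obtain a real K\"ahler form $\omega'$ on $\PP^2$ which equals $\omega$ outside a smaller ball. Extend the almost complex structure from $\PP^2\setminus B$ to a real $\omega'$-tame structure on $\PP^2$, and perturb it slightly to a generic real one.

Immersed curves are regular, so all our curves persist. The real ones remain real and without solitary nodes, and the others remain non-real. A generic structure has exactly $N_d$ curves of degree $d$ through $P'$, so there are no further curves.

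Finally, $\omega'$ is joined to a multiple of the Fubini--Study form by a segment of cohomologous real K\"ahler forms. Moser's isotopy for this segment can be chosen to commute with the conjugation. It carries the structure and the points to those required.
\end{proof}

\begin{example}
By Theorem \ref{tplane} and the known values of $W_d$ (see \cite{ABL}), the least numbers of real rational pseudo-holomorphic curves through $3d-1$ real points are as follows.
\begin{center}
\begin{tabular}{|l||c|c|c|c|c|}
\hline
$d$ & 3 & 4 & 5 & 6 & 7\\
\hline\hline
$\min R_d$ & 8 & 240 & 18264 & 2845440 & 792731520\\
\hline
$N_d$ & 12 & 620 & 87304 & 26312976 & 14616808192\\
\hline
\end{tabular}
\end{center}
\end{example}

\begin{thebibliography}{99}

\bibitem{ABL} Arroyo, A., Brugall\'e, E., and L\'opez de Medrano, L.: Recursive formulas for Welschinger invariants of the projective plane. {\it Int. Math. Res. Not.} (2011), no. 5, 1107--1134.

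\bibitem{Br} Brugall\'e, E.: G\'eom\'etries \'enum\'eratives complexe, r\'eelle et tropicale. arXiv:0808.0019.

\bibitem{BIMS} Brugall\'e, E., Itenberg, I., Mikhalkin, G., and Shaw, K.: Brief introduction to tropical geometry. arXiv:1502.05950.

\bibitem{BM} Brugall\'e, E., and Mikhalkin, G.: Enumeration of curves via floor diagrams. {\it C. R. Math. Acad. Sci. Paris} {\bf 345} (2007), no. 6, 329--334.

\bibitem{DK} Degtyarev, A., and Kharlamov, V.: Topological properties of real algebraic varieties: du c\^ot\'e de chez Rokhlin. {\it Russian Math. Surveys} {\bf 55} (2000), no. 4, 735--814.

\bibitem{GT} Gilbarg, D., and Trudinger, N.: {\it Elliptic partial differential equations of second order}. Second edition, Springer, 1983.

\bibitem{HLS} Hofer, H., Lizan, V., and Sikorav, J.-C.: On genericity for holomorphic curves in four-dimensional almost-complex manifolds. {\it J. Geom. Anal.} {\bf 7} (1997), 149--159.

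\bibitem{IKS1} Itenberg, I., Kharlamov, V., and Shustin, E.: Welschinger invariant and enumeration of real rational curves. {\it Int. Math. Res. Not.} (2003), no. 49, 2639--2653.

\bibitem{IKS2} Itenberg, I., Kharlamov, V., and Shustin, E.: Logarithmic equivalence of Welschinger and Gromov--Witten invariants. {\it Russian Math. Surveys} {\bf 59} (2004), no. 6, 1093--1116.

\bibitem{IKS3} Itenberg, I., Kharlamov, V., and Shustin, E.: Welschinger invariants of real Del Pezzo surfaces of degree $\ge3$. arXiv:1108.3369.

\bibitem{MS} McDuff, D., and Salamon, D.: {\it $J$-holomorphic curves and symplectic topology}. Second edition, Amer. Math. Soc., 2012.

\bibitem{Mi} Mikhalkin, G.: Enumerative tropical algebraic geometry in $\R^2$. {\it J. Amer. Math. Soc.} {\bf 18} (2005), 313--377.

\bibitem{W1} Welschinger, J.-Y.: Invariants of real symplectic 4-manifolds and lower bounds in real enumerative geometry. {\it Invent. Math.} {\bf 162} (2005), no. 1, 195--234.

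\bibitem{W2} Welschinger, J.-Y.: Optimalit\'e, congruences et calculs d'invariants des vari\'et\'es symplectiques r\'eelles de dimension quatre. arXiv:0707.4317.

\bibitem{W3} Welschinger, J.-Y.: Invariants entiers en g\'eom\'etrie \'enum\'erative r\'eelle. {\it Proceedings of the International Congress of Mathematicians} (Hyderabad, 2010). arXiv:1003.2707.

\end{thebibliography}
\end{document}
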